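\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{rigthm}{Rigidity Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Escaping orbits in piecewise smooth outer billiards and ping-pongs]{Escaping orbits in piecewise smooth outer billiards\\ and Fermi--Ulam ping-pongs}
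\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a planar convex body bounded by finitely many $C^3$ arcs of positive curvature. Let $J(K)$ be the sum of the jumps of its radius of curvature, each weighted by the cube of the width in the corresponding direction. We prove that if $J(K)\neq0$, then the outer billiard about $K$ has orbits escaping to infinity. This condition is open and dense, and it holds for explicit tables bounded by three circular arcs. This settles the generic strictly convex case of Moser's question on piecewise smooth tables. The same argument produces Fermi acceleration in Ulam's model with a $C^1$ wall motion: one jump per period in the acceleration of the wall is enough, however small it is. Both results follow from a rigidity theorem, which says that invariant graphs can accumulate at infinity only if $J=0$. Its proof carries a mechanism of Sorrentino from the singular part of the curvature to the singular part of its derivative.
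\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K\subset\R^2$ be a compact strictly convex body. Through a point $x\notin K$ pass two supporting lines of $K$, and an orientation of $\partial K$ selects one of them. The \emph{outer billiard map} $T$ is the half-turn of $x$ about the point where that line touches $K$. In the \emph{Fermi--Ulam ping-pong} \cite{Fer49,Ula61}, a free particle on a line bounces elastically between a fixed wall and a wall whose distance $\ell(t)>0$ from it varies periodically. Both systems are area-preserving twist maps near infinity, and for both the basic problem is whether an orbit can get there.

For sufficiently smooth data it cannot, because KAM theory provides invariant curves arbitrarily far away. For tables of positive curvature this is due to J.~Moser and R.~Douady \cite{Mos73,Dou82}. For the ping-pong see L.~Pustyl'nikov \cite{Pus83} and S.~Laederich--M.~Levi \cite{LL91}. Moser asked what happens when the table is only piecewise smooth (see \cite{Mos73,Mos78} and the introduction of \cite{DF09}). Ulam had conjectured, on the basis of experiments with a piecewise smooth wall, that the energy of the particle can tend to infinity \cite{Ula61}.

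\medskip
\noindent{\bf Question (Moser, Ulam):} \emph{Do piecewise smooth tables, and piecewise smooth wall motions, have orbits escaping to infinity?}
\medskip

The positive answers known to us all concern \emph{discontinuous} maps. For outer billiards, they are R.~Schwartz's kites \cite{Sch07} and the semicircle of D.~Dolgopyat--B.~Fayad \cite{DF09}, whose boundaries contain segments. For the ping-pong, they are the examples of V.~Zharnitsky \cite{Zha98} and of J.~De Simoi--D.~Dolgopyat \cite{DD12}, in which the wall motion is not $C^1$. See \cite{LM26} for recent work on the breaking of individual invariant curves in this model.

Less is known when the map is continuous, that is, when the table is strictly convex or $\ell$ is $C^1$. P.~Boyland \cite{Boy96} proved that a corner or a jump of curvature destroys the invariant curves \emph{near the table}, in analogy with A.~Hubacher's theorem for inner billiards \cite{Hub87}. He also explained why such criteria do not reach infinity. N.~Dobbs, T.~Nowicki and G.~\'Swirszcz \cite{DNS14} found periodic orbits accumulating at infinity for the Reuleaux triangle. Very recently, A.~Sorrentino \cite{Sor26} obtained escaping orbits for $C^1$-generic centrally symmetric strictly convex tables. These tables come from Baire's theorem and have a purely singular curvature measure, so no arc of their boundary is smooth.

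This paper treats the piecewise smooth problem in the continuous case.

\medskip
\noindent{\bf Main Theorem (informal statement).} {\it A piecewise smooth strictly convex table, or a piecewise smooth $C^1$ wall motion, has orbits escaping to infinity unless one explicit number vanishes.}
\medskip

We first define this number.

\subsection{Piecewise smooth tables and walls}
A periodic function is \emph{piecewise $C^3$} if there is a set $\Sigma$ of \emph{break points}, finite in each period, such that the function is $C^3$ on the closure of every component of $\R\setminus\Sigma$. We write $[\varphi](t):=\varphi(t+)-\varphi(t-)$.

A \emph{piecewise smooth table} is a compact convex body $K$ bounded by finitely many $C^3$ arcs, each with positive curvature up to its endpoints. Corners are allowed. Put $\bn(\theta):=(\cos\theta,\sin\theta)$ and $\bt(\theta):=(-\sin\theta,\cos\theta)$. The support function $h(\theta):=\max_{x\in K}x\cdot\bn(\theta)$ is $C^1$ and piecewise $C^3$, and the boundary point with outward normal $\bn(\theta)$ is $p(\theta)=h\bn+h'\bt$. Every exterior point has a unique expression $x=p(\theta)+s\,\bt(\theta)$ with $s>0$, and
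\[
T\bigl(p(\theta)+s\,\bt(\theta)\bigr)=p(\theta)-s\,\bt(\theta).
\]
We call $s$ the \emph{tangent length} of $x$. The radius of curvature is $r=h+h''$. It vanishes on the normal directions at a corner. The width of $K$ is $w(\theta)=h(\theta)+h(\theta+\pi)$.

A \emph{piecewise smooth wall} is a positive $\tau$-periodic function $\ell$ which is $C^1$ and piecewise $C^3$.

\begin{definition}
The \emph{jump invariants} of a table and of a wall are the finite sums
\[
J(K):=\sum_{\theta\in\R/2\pi\Z}w(\theta)^3\,[r](\theta),\qquad\qquad J(\ell):=\sum_{t\in\R/\tau\Z}\ell(t)^3\,[\ell''](t).
\]
\end{definition}

The \emph{type} of a wall consists of its period and a non-empty set $\Sigma$ of permitted break points. The type of a table consists of such a set $\Sigma$ and the list of those complementary arcs that correspond to corners. We give the walls or tables of one type the topology of $C^3$ convergence on each closed arc.

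\subsection{Main Theorem}

\begin{mainthm}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $K$ be a piecewise smooth table with $J(K)\ne0$. For every sufficiently large $\rho$ there is a point $x$ of tangent length $\rho$ such that $|T^nx|\to\infty$ as $n\to+\infty$.
\item Let $\ell$ be a piecewise smooth wall with $J(\ell)\ne0$. For every sufficiently large $\rho$ there is a motion of the ping-pong which leaves the fixed wall with speed $\rho$, is defined for all later times, and has speed tending to infinity.
\item Among the tables or the walls of any given type, those with $J\neq0$ form an open and dense set.
\end{enumerate}
\end{mainthm}

\begin{remark}\label{rem:main}
{\bf (i)} If there is exactly one jump, or if all jumps have the same sign, then $J\neq0$. For instance, the $1$-periodic wall given on $[0,1]$ by
\[
\ell(t)=1+\varepsilon\,t(1-t)(1-2t),\qquad 0<\varepsilon\le1,
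\]
is $C^1$ with Lipschitz derivative and has $J(\ell)=-12\varepsilon$.

\noindent{\bf (ii)} Replacing the sides of a scalene triangle by circular arcs of the same large radius gives a table with $J\ne0$. There are also $C^1$ examples bounded by six circular arcs. See Appendix~\ref{app:examples}.

\noindent{\bf (iii)} Since $\rho$ is arbitrary, there are uncountably many escaping orbits. Moreover, no invariant Jordan curve of $T$ encloses a sufficiently large disk.

\noindent{\bf (iv)} We do not treat tables containing segments, nor the case $J=0$. The latter includes tables with an axis of symmetry, such as a lens bounded by two circular arcs, and tables of constant width. In related systems, jumps of opposite signs can compensate each other along an invariant curve (the \emph{cancellation orbits} of \cite{HW83,Bul86}), and we do not know whether this happens at infinity when $J=0$.
\end{remark}

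\subsection{Strategy of the proof}

Our starting point is the mechanism behind the rigidity theorem of \cite{Sor26}. Orbits on an invariant graph keep their order. As long as they do not meet the singular part of the curvature measure, their infinitesimal separation obeys a law which soon violates that order. They must therefore return to the singular part quickly, and this constrains the graph.

In our setting the curvature measure is absolutely continuous, and the linearized dynamics gives no obstruction. We apply the same principle to the \emph{derivative} of the curvature, whose singular part consists of the jumps. Pairs of orbits are then replaced by triples.

\medskip
\noindent{\bf $\bullet$ Step 1 (A common model):} Both systems are instances of a particle bouncing between two moving walls, to which we attach a number $J$. The description of outer billiards as an impact oscillator is due, with one wall, to Boyland \cite{Boy96}.

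\medskip
\noindent{\bf $\bullet$ Step 2 (Rigidity of invariant graphs):} We prove the following statement, made precise in Theorem~\ref{thm:rigidity}.

\begin{rigthm}
If the two-wall system has invariant graphs of arbitrarily large height, then $J=0$.
\end{rigthm}

If $J\ne0$, an interval on the graph which avoids the break points during $N$ periods has length $O(N^{-5/3})$. But the preimages of the break points leave gaps of length at least a constant times $N^{-1}$. This excludes all rotation numbers at once, so no perturbation of the table is needed.

\medskip
\noindent{\bf $\bullet$ Step 3 (Escaping orbits):} The absence of invariant graphs yields escaping orbits. This principle goes back to Birkhoff and Mather \cite{Bir32,Mat91}; see also \cite{LC23}. Our maps are only Lipschitz and only defined at high speed, so we give a direct proof.

\subsection{Organization of the article}
\begin{itemize}
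\item {\bf Section \ref{sec:setting}} introduces the two-wall system.
\item {\bf Section \ref{sec:rigidity}} proves the Rigidity Theorem, after an informal description of the argument.
\item {\bf Section \ref{sec:escape}} constructs escaping orbits and completes the proof of the Main Theorem.
\item {\bf Appendix \ref{app:proofs}} contains the computations for Section \ref{sec:setting}, and {\bf Appendix \ref{app:examples}} the piecewise circular examples.
\end{itemize}

\section{Setting and background}\label{sec:setting}

\noindent{\bf Notation.} Throughout, we fix the following data.
\begin{itemize}
\item $k\in\{0,1\}$. We put $\sn x:=x$ if $k=0$, $\sn x:=\sin x$ if $k=1$, and $\cs:=\sn'$.
\item $h_0,h_1$ are $\tau$-periodic, $C^1$ and piecewise $C^3$, with break points in $\Sigma$, and $w:=h_0+h_1>0$.
\item $r_j:=h_j''+kh_j$. Indices of $h_j$, $r_j$ and of the objects built from them are read modulo $2$.
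\item Constants in $O(\cdot)$ depend only on these data. In $O_u(\cdot)$ and $o_u(\cdot)$ they may also depend on an invariant graph $u$.
\end{itemize}
The function $w^3(r_0+r_1)$ is periodic and piecewise $C^1$. Hence
\begin{equation}\label{eq:J}
J:=\sum_{t\in\Sigma/\tau\Z}w(t)^3\,[r_0+r_1](t)=-\int_0^\tau\bigl(w^3(r_0+r_1)\bigr)'\dd t ,
\end{equation}
where the derivative is taken pointwise off $\Sigma$.

\subsection{The two-wall system}
A particle moves according to $\ddot y+ky=0$ in the region $-h_1(t)\le y\le h_0(t)$ and is reflected elastically by the two walls. Let $E$ be the plane of solutions of this equation, with the area form $\omega(y,z):=y\dot z-\dot yz$. For $y,z\in E$,
\begin{equation}\label{eq:wronskian}
y(t)z(t')-y(t')z(t)=\omega(y,z)\sn(t'-t).
\end{equation}
Define $e_t:=\sn(\,\cdot-t)\in E$ and $p_j(t):=h_j(t)\cs(\,\cdot-t)+h_j'(t)e_t\in E$. The latter is the solution tangent to $h_j$ at time $t$. Differentiation in $t$ gives
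\begin{equation}\label{eq:dp}
\partial_te_t=-\cs(\,\cdot-t),\qquad p_j'(t)=r_j(t)\,e_t\quad(t\notin\Sigma).
\end{equation}

A fast particle hits the walls alternately. Let $t_j$ be the time of the $j$-th impact, which is on the wall $h_0$ for even $j$, and let $s_j>0$ be the speed relative to the wall at that impact. Let $y_j\in E$ be $(-1)^j$ times the free motion that ends at time $t_j$. The law of reflection reads
\begin{equation}\label{eq:reflection}
y_j=p_j(t_j)+s_je_{t_j},\qquad y_{j+1}=-p_j(t_j)+s_je_{t_j}.
\end{equation}

\begin{remark}\label{rem:dictionary}
{\bf (i)} The ping-pong is the case $k=0$, $h_0=0$, $h_1=\ell$. Here $J=J(\ell)$.

\noindent{\bf (ii)} For a table $K$ take $k=1$, $\tau=2\pi$, $h_0=h$ and $h_1=h(\,\cdot+\pi)$. Then $J=2J(K)$. Identify $x\in\R^2$ with the function $x\cdot\bn\in E$. Then $e_t=\bt(t)$ and $(-1)^jp_j(t)=p(t+j\pi)$. With $x_j:=(-1)^jy_j$ and $\theta_j:=t_j+j\pi$, equations \eqref{eq:reflection} become
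\[
x_j=p(\theta_j)+s_j\bt(\theta_j),\qquad x_{j+1}=p(\theta_j)-s_j\bt(\theta_j).
\]
So $(x_j)$ is an orbit of $T$, and $|x_j|=s_j+O(1)$.

\noindent{\bf (iii)} The system is reversible. If $(t_j,s_j)$ is an orbit, then $(-t_{-j},s_{-j})$ is an orbit for the walls $h_j(-t)$. This change of walls turns $J$ into $-J$.
\end{remark}

\subsection{The impact maps}
For small $d:=t'-t>0$ put
\begin{align*}
S_j^+(t,t')&:=\frac{h_{j+1}(t')+h_j(t)\cs d}{\sn d}+h_j'(t),\\
S_j^-(t,t')&:=\frac{h_j(t)+h_{j+1}(t')\cs d}{\sn d}-h_{j+1}'(t').
\end{align*}
These are the relative speeds at the two ends of a flight from time $t$ to time $t'$. Let also $\gamma_j:=\frac12\int_0^\tau(h_j'^2-kh_j^2)\dd t$. The following standard facts are verified in Appendix~\ref{app:proofs}.

\begin{lemma}\label{lem:basic}
There are positive constants $d_*<1$, $B$, $c_1$, $c_2$ and $s_*\ge5B$ with the following properties. Write $D:=\{(t,t'):0<t'-t<d_*\}$.
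\begin{enumerate}[label=\textup{(\alph*)}]
\item On $D$ the functions $S_j^\pm$ are positive and locally Lipschitz, and
\begin{equation}\label{eq:twist}
\partial_{t'}S_j^+=-\frac{S_j^-}{\sn d}<0,\qquad \partial_tS_j^-=\frac{S_j^+}{\sn d}>0 .
\end{equation}
\item For $s\ge s_*$ there is a unique $t'$ with $(t,t')\in D$ and $S_j^+(t,t')=s$. The map
\[
f_j(t,s):=(t',s'),\qquad s':=S_j^-(t,t'),
\]
sends the $j$-th impact to the next one. It is continuous and injective, and
\begin{equation}\label{eq:step}
|s'-s|\le B,\qquad t'-t=\frac{w(t)}s+O(s^{-2}),\qquad \frac{c_1}s\le t'-t\le\frac{c_2}s\le\frac{d_*}2 .
\end{equation}
\item For $0<d<d_*$,
\[
\frac12\int_0^\tau S_j^+(t,t+d)^2\dd t-\gamma_j=\frac12\int_0^\tau S_j^-(t'-d,t')^2\dd t'-\gamma_{j+1}.
\]
\end{enumerate}
\end{lemma}

Applying \eqref{eq:step} twice, we see that along an orbit
\begin{equation}\label{eq:twosteps}
t_{j+2}-t_j=\frac{2w(t_j)}{s_j}+O(s_j^{-2}).
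\end{equation}

\section{Rigidity Theorem}\label{sec:rigidity}

\begin{definition}
An \emph{invariant graph} is a pair $u=(u_0,u_1)$ of continuous $\tau$-periodic functions $u_j:\R\to[s_*,\infty)$ such that $f_j$ maps the graph of $u_j$ onto the graph of $u_{j+1}$, for $j=0,1$. Its \emph{height} is $\min(\min u_0,\min u_1)$.
\end{definition}

We write $f_j(t,u_j(t))=(g_j(t),u_{j+1}(g_j(t)))$. The map $g_j$ is a continuous bijection of $\R$ commuting with translation by $\tau$, so it is an increasing homeomorphism. Every $t_0\in\R$ determines an orbit on the graph, given by $t_{j+1}=g_j(t_j)$ and $s_j=u_j(t_j)$ for $j\in\Z$.

\begin{theorem}[{\bf Rigidity Theorem}]\label{thm:rigidity}
If $J\neq0$, there is $\rho_*$ such that no invariant graph has height greater than $\rho_*$.
\end{theorem}

\subsection{Heuristic explanation}
This subsection is not used in the proofs. At high speed, the map over one period resembles a recurrence
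\[
x_{n+1}-2x_n+x_{n-1}=V'(x_n),
\]
where $V''$ is a small sawtooth. Its jumps come from those of $r_0$ and $r_1$. Since $V''$ is periodic, they are balanced by a constant slope $V'''=c$, proportional to $-J$.

Consider two orbits on an invariant curve at distance $\lambda$, and a third between them at relative position $z\in(0,1)$. Suppose that no jump separates them and that $\lambda$ stays roughly constant. Then
\[
z_{n+1}-2z_n+z_{n-1}\approx-\tfrac c2\,\lambda\,z_n(1-z_n).
\]
The force has one sign, so the middle orbit crosses one of the others within about $\lambda^{-1/2}$ steps, in the future or in the past. This is forbidden, and a jump has to intervene first. However, some intervals of length $\lambda$ avoid the jumps for about $\lambda^{-1}$ steps.

Two points need care. We must identify the sign of the force on a curve which is only Lipschitz (Sections \ref{sec:shape} and \ref{sec:triples}). We must also allow $\lambda$ to vary arbitrarily (Section \ref{sec:return}).

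\subsection{The shape of a high invariant graph}\label{sec:shape}

We start with Birkhoff's Lipschitz estimate.

\begin{lemma}\label{lem:lipschitz}
For an invariant graph, the functions $u_j$, $g_j$ and $g_j^{-1}$ are Lipschitz.
\end{lemma}

\begin{proof}
We have $u_j(t)=S_j^+(t,g_j(t))=S_{j-1}^-(g_{j-1}^{-1}(t),t)$. Modulo translation by $\tau$, the pairs occurring here lie in a compact subset of $D$. By Lemma~\ref{lem:basic}~(a), there are $c,C>0$ such that for $t<\tilde t$ close enough
\[
c\bigl(g_{j-1}^{-1}(\tilde t)-g_{j-1}^{-1}(t)\bigr)-C(\tilde t-t)\le u_j(\tilde t)-u_j(t)\le C(\tilde t-t)-c\bigl(g_j(\tilde t)-g_j(t)\bigr).
\]
Since $g_j$ and $g_{j-1}^{-1}$ are increasing, all the claims follow.
\end{proof}

The next lemma adapts the Riccati argument of E.~Hopf \cite{Hop48}.

\begin{lemma}\label{lem:shape}
Let $u$ be an invariant graph of sufficiently large height $\rho$, and put $R:=u_0(0)w(0)$. Then $R$ is comparable to $\rho$, and:
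\begin{enumerate}[label=\textup{(\alph*)}]
\item $u_j=R/w+O(R^{1/2})$ everywhere, and $u_j'=-Rw'/w^2+O(R^{1/2})$ almost everywhere;
\item for almost every $t_0$ and every $j$ with $0\le t_j-t_0\le2\tau$,
\[
\frac{\partial t_j}{\partial t_0}=\frac{w(t_j)^2}{w(t_0)^2}\bigl(1+O(R^{-1/2})\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:lipschitz}, for almost every $t_0$ the following holds for all $j\in\Z$: $t_j\notin\Sigma$, the derivative $\sigma_j:=u_j'(t_j)$ exists, and $\nu_j:=\partial t_j/\partial t_0$ exists and is positive. Fix such a $t_0$ and put $Z_j:=-\partial y_j/\partial t_0\in E$. Differentiating \eqref{eq:reflection} with the help of \eqref{eq:dp}, we find
\begin{gather*}
Z_j(t_j)=Z_{j+1}(t_j)=s_j\nu_j>0,\\
\dot Z_j(t_j)=-\bigl(\sigma_j+r_j(t_j)\bigr)\nu_j,\qquad \dot Z_{j+1}(t_j)=-\bigl(\sigma_j-r_j(t_j)\bigr)\nu_j .
\end{gather*}
Let $Z:\R\to\R$ be equal to $Z_j$ on $[t_{j-1},t_j]$. It is continuous. It is positive, because it is positive at the ends of each of these intervals, whose length is less than $1$. Its logarithmic derivative is decreasing on each interval and bounded at the ends, hence bounded on $\R$.

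Consider the bounded function $\zeta:=w^2(\dot Z/Z-w'/w)$, taken right-continuous. At $t_j$ it jumps by $2r_j(t_j)w(t_j)^2/s_j$. Between impacts, since $w''+kw=r_0+r_1$, it satisfies $\zeta'=-w(r_0+r_1)-\zeta^2/w^2$. Therefore, for $t<\tilde t$,
\begin{equation}\label{eq:riccati}
\zeta(\tilde t)-\zeta(t)=\mathcal E(t,\tilde t)-\int_t^{\tilde t}\frac{\zeta^2}{w^2},\qquad
\mathcal E(t,\tilde t):=\sum_{t<t_j\le\tilde t}\frac{2r_j(t_j)w(t_j)^2}{s_j}-\int_t^{\tilde t}w(r_0+r_1).
\end{equation}
Let $\tilde t-t\le1$. By \eqref{eq:twosteps}, the sum differs by $O(1/\rho)$ from $\sum(r_jw)(t_j)(t_{j+2}-t_j)$. The even and odd terms of the latter form Riemann sums, of mesh $O(1/\rho)$, for the piecewise Lipschitz functions $r_0w$ and $r_1w$. Hence $|\mathcal E(t,\tilde t)|\le\varepsilon$ for some $\varepsilon=O(1/\rho)$.

Let $\mu:=\sup|\zeta|$ and suppose that $\mu\ge4\varepsilon$. Choose $t$ with $|\zeta(t)|\ge\mu-\varepsilon$. If $\zeta(t)<0$, then \eqref{eq:riccati} gives $\zeta\le-\mu/2$ on $[t,t+1]$, and so
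\[
-\mu\le\zeta(t+1)\le-\mu+2\varepsilon-\frac{\mu^2}{4\max w^2}.
\]
If $\zeta(t)>0$, the same argument applies backwards on $[t-1,t]$. In all cases $\mu=O(\rho^{-1/2})$, that is,
\begin{equation}\label{eq:logder}
\dot Z/Z=w'/w+O(\rho^{-1/2}).
\end{equation}

Since $\dot Z_j(t_j)/Z_j(t_j)=-\sigma_j/s_j+O(1/\rho)$, we obtain $(\log u_jw)'=O(\rho^{-1/2})$ almost everywhere. Thus each $u_jw$ is constant up to a factor $1+O(\rho^{-1/2})$. By \eqref{eq:step} we may take the constant to be $R$ for both values of $j$. This gives (a) and the comparability of $R$ and $\rho$.

By \eqref{eq:logder}, $Z/w$ is constant on $[t_0,t_0+2\tau]$ up to a factor $1+O(R^{-1/2})$. Now (b) follows from $\nu_j=Z(t_j)/s_j$, $\nu_0=1$ and (a).
\end{proof}

Let $M$ be the least even integer with $M\ge R\int_0^\tau w^{-2}$. By \eqref{eq:step} and Lemma~\ref{lem:shape}~(a), we have $\int_{t_j}^{t_{j+1}}w^{-2}=R^{-1}(1+O(R^{-1/2}))$. Hence every orbit on the graph satisfies
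\begin{equation}\label{eq:M}
t_{j+M}-t_j=\tau+O(R^{-1/2}),\qquad t_{j+2}-t_j=\frac{2w(t_j)^2}R\bigl(1+O(R^{-1/2})\bigr).
\end{equation}

\subsection{Triples of orbits}\label{sec:triples}

Consider three orbits on an invariant graph $u$, with impact times $\alpha_j<t_j<\beta_j$ and free motions $y_j^\alpha,y_j,y_j^\beta$. Put
\[
\xi_j:=t_j-\alpha_j,\qquad\eta_j:=\beta_j-t_j,\qquad\lambda_j:=\xi_j+\eta_j,\qquad A_j:=\omega\bigl(y_j-y_j^\alpha,\;y_j^\beta-y_j\bigr).
\]
For an outer billiard, $A_j$ is twice the signed area of the triangle formed by the three points. It takes the place of the curvature of the invariant curve, which need not exist. By Lemma~\ref{lem:lipschitz}, the ratios $\xi_{j+1}/\xi_j$ and $\eta_{j+1}/\eta_j$ are bounded above and below by positive constants depending on $u$.

We say that the triple is \emph{$\delta$-regular at time $j$} if $\lambda_j\le\delta$ and $[\alpha_j,\beta_j]\cap\Sigma=\emptyset$.

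\begin{lemma}\label{lem:onestep}
Let the triple be $\delta$-regular at time $j$, with $\delta\le1$. Then $A_j=O_u(\xi_j\eta_j)$, and
\begin{gather}
A_{j+1}-A_j=\xi_j\eta_j\lambda_j\bigl(s_j\,r_j'(t_j)-3\,r_j(t_j)\,\bar\sigma_j+o_u(1)\bigr),\label{eq:area}\\
A_{j+1}\sn(t_{j+1}-t_j)=s_js_{j+1}\bigl(\xi_j\eta_{j+1}-\xi_{j+1}\eta_j\bigr)+O_u(\xi_j\eta_j\lambda_j).\label{eq:ratio}
\end{gather}
Here $\bar\sigma_j$ is a convex combination of the mean slopes of $u_j$ on $[\alpha_j,t_j]$ and on $[t_j,\beta_j]$, and $o_u(1)\to0$ as $\delta\to0$, uniformly in the triple.
\end{lemma}

\begin{proof}
We drop the index $j$ and write $r,r'$ for the values at $t=t_j$. Let $\sigma_-,\sigma_+$ be the two mean slopes, which are $O_u(1)$. Denote by $P_-,P_+$ the increments of $x\mapsto p_j(x)$ on $[\alpha,t]$ and $[t,\beta]$, and by $U_-,U_+$ those of $x\mapsto u_j(x)e_x$. By \eqref{eq:reflection},
\[
A_j=\omega(U_-+P_-,U_++P_+),\qquad A_{j+1}=\omega(U_--P_-,U_+-P_+).
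\]
Use the coordinates $y\mapsto(y(t),\dot y(t))$ on $E$, in which $\omega$ is the determinant and $e_{t+x}=(-\sn x,\cs x)$. The function $r_j'$ is uniformly continuous on the components of $\R\setminus\Sigma$. Hence \eqref{eq:dp} gives
\begin{align*}
P_-&=\bigl(\tfrac12r\xi^2+O(\xi^3),\ r\xi-\tfrac12r'\xi^2+o(\xi^2)\bigr),\\
P_+&=\bigl(-\tfrac12r\eta^2+O(\eta^3),\ r\eta+\tfrac12r'\eta^2+o(\eta^2)\bigr),\\
U_-&=\bigl(-s\xi+\sigma_-\xi^2+O_u(\xi^3),\ \sigma_-\xi+O_u(\xi^2)\bigr),\\
U_+&=\bigl(-s\eta-\sigma_+\eta^2+O_u(\eta^3),\ \sigma_+\eta+O_u(\eta^2)\bigr).
\end{align*}
In particular $A_j=O_u(\xi\eta)$. Up to errors $o_u(\xi\eta\lambda)$,
\begin{align*}
\omega(P_-,U_+)&=\xi\eta\bigl(rs-\tfrac12sr'\xi+\tfrac12r\sigma_+(\xi+2\eta)\bigr),\\
\omega(U_-,P_+)&=\xi\eta\bigl(-rs-\tfrac12sr'\eta+\tfrac12r\sigma_-(2\xi+\eta)\bigr).
\end{align*}
Since $A_{j+1}-A_j=-2\omega(P_-,U_+)-2\omega(U_-,P_+)$, we obtain \eqref{eq:area} with
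\[
\bar\sigma=\frac{(2\xi+\eta)\sigma_-+(\xi+2\eta)\sigma_+}{3\lambda}.
\]

For \eqref{eq:ratio}, put $\Delta_-:=y_{j+1}-y_{j+1}^\alpha$ and $\Delta_+:=y_{j+1}^\beta-y_{j+1}$. For $i=j$ and $i=j+1$, the first coordinates of the expansions above give
\[
\Delta_-(t_i)=-s_i\xi_i+O_u(\xi_i^2),\qquad\Delta_+(t_i)=-s_i\eta_i+O_u(\eta_i^2).
\]
This uses only that $r_i$ is bounded and $u_i$ is Lipschitz. Now apply \eqref{eq:wronskian} to $\Delta_-,\Delta_+$ at the times $t_j,t_{j+1}$.
\end{proof}

A single increment \eqref{eq:area} has no definite sign. Their sum over a period does.

\begin{proposition}\label{prop:period}
Suppose that $J<0$. There is $\rho_*$ such that, for every invariant graph $u$ of height greater than $\rho_*$, there are $\delta_0,c>0$ with the following property. If a triple is $\delta_0$-regular at the times $0,\dots,M$, then
\begin{gather}
A_M-A_0\ge c\,\xi_0\eta_0\lambda_0,\label{eq:gain}\\
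\frac{\eta_M}{\xi_M}-\frac{\eta_0}{\xi_0}=\kappa\,\frac{A_0}{\xi_0^2}+O_u\Bigl(\frac{\eta_0}{\xi_0}\lambda_0\Bigr)\quad\text{for some }\kappa\ge c.\label{eq:drift}
\end{gather}
\end{proposition}

\begin{proof}
Choose $\delta_0\le1/R$ so small that the term $o_u(1)$ in \eqref{eq:area} has modulus at most $1$. Let $0\le j<M$. Integrating Lemma~\ref{lem:shape}~(b), which applies by \eqref{eq:M}, we get
\[
\xi_j\eta_j\lambda_j=\xi_0\eta_0\lambda_0\,\frac{w(t_j)^6}{w(t_0)^6}\bigl(1+O(R^{-1/2})\bigr).
\]
By Lemma~\ref{lem:shape}~(a), the bracket in \eqref{eq:area} equals
\[
R\Bigl(\frac{r_j'}w+\frac{3r_jw'}{w^2}\Bigr)(t_j)+O(R^{1/2})=R\,\frac{(w^3r_j)'(t_j)}{w(t_j)^4}+O(R^{1/2}).
\]
Multiplying these and using \eqref{eq:M}, we obtain
\[
A_{j+1}-A_j=\frac{R^2\,\xi_0\eta_0\lambda_0}{2w(t_0)^6}\,(t_{j+2}-t_j)\Bigl((w^3r_j)'(t_j)+O(R^{-1/2})\Bigr).
\]
Sum over even and over odd $j$ separately. We get Riemann sums of mesh $O(1/R)$ for the periodic, piecewise continuous functions $(w^3r_0)'$ and $(w^3r_1)'$, on intervals of length $\tau+O(R^{-1/2})$. By \eqref{eq:J},
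\[
A_M-A_0=\frac{R^2\,\xi_0\eta_0\lambda_0}{2w(t_0)^6}\bigl(-J+o(1)\bigr),
\]
where $o(1)\to0$ as $R\to\infty$, uniformly in the graph and in the triple. This determines $\rho_*$ and proves \eqref{eq:gain}.

From here on the constants depend on $u$, and so may depend on $M$. By \eqref{eq:area}, $A_{j+1}=A_0+O_u(\xi_0\eta_0\lambda_0)$. Divide \eqref{eq:ratio} by $s_js_{j+1}\xi_j\xi_{j+1}$ and sum over $0\le j<M$. This gives \eqref{eq:drift} with
\[
\kappa=\sum_{j=0}^{M-1}\frac{\sn(t_{j+1}-t_j)}{s_js_{j+1}}\cdot\frac{\xi_0^2}{\xi_j\xi_{j+1}},
\]
which is bounded below by a positive constant depending only on $u$.
\end{proof}

\subsection{Forced return to the break points: proof of Theorem \ref{thm:rigidity}}\label{sec:return}

The next estimate is a universal bound obtained from a blow-up argument, in the spirit of Keller and Osserman \cite{Kel57,Oss57}.

\begin{proposition}\label{prop:return}
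Let $J<0$ and let $u$ be an invariant graph of height greater than $\rho_*$. There are $\delta,C>0$ with the following property. Let $N\ge2$, and suppose that the iterates $[\alpha_j,\beta_j]$ of an interval $[\alpha_0,\beta_0]$ have length at most $\delta$ and avoid $\Sigma$ for all $|j|\le NM$. Then
\[
\beta_0-\alpha_0\le C\,N^{-5/3}.
\]
\end{proposition}

\begin{proof}
In this proof $c,C$ denote positive constants which depend on $u$, but not on $N$, on the interval or on $\delta\le\delta_0$. Let $t_0$ be the midpoint of $[\alpha_0,\beta_0]$, and define
\[
q_n:=A_{nM}\,\frac{\eta_{nM}}{\xi_{nM}},\qquad |n|\le N .
\]
Since $A_j=O_u(\xi_j\eta_j)$, we have $|q_n|\le C$.

Fix $-N\le n<N$. Write $A,\xi,\eta,\lambda$ for the values at time $nM$, and $\hat A,\hat\xi,\hat\eta$ for those at time $(n+1)M$. As $M$ is even, Proposition~\ref{prop:period} applies between these two times. Also $\hat\eta/\hat\xi\ge c\,\eta/\xi$. Therefore
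\[
q_{n+1}-q_n=(\hat A-A)\frac{\hat\eta}{\hat\xi}+A\Bigl(\frac{\hat\eta}{\hat\xi}-\frac\eta\xi\Bigr)\ge c\,\eta^2\lambda+c\,\frac{q_n^2}{\eta^2}-C|q_n|\lambda .
\]
The last term satisfies
\[
C|q_n|\lambda\le\frac c2\,\frac{q_n^2}{\eta^2}+\frac{C^2}{2c}\,\eta^2\lambda^2 ,
\]
so it is absorbed by the other two once we fix $\delta\le\min(\delta_0,c^2/C^2)$. Using $\lambda\ge\eta$ and renaming $c$, we arrive at
\begin{equation}\label{eq:blowup}
q_{n+1}-q_n\ge c\Bigl(\eta^3+\frac{q_n^2}{\eta^2}\Bigr)\ge c\,(\eta^3)^{2/5}\Bigl(\frac{q_n^2}{\eta^2}\Bigr)^{3/5}=c\,|q_n|^{6/5}.
\end{equation}
The last bound no longer involves the lengths of the intervals.

Suppose that $q_1>0$. Then $0<q_n\le C$ for $1\le n\le N$, and for $1\le n<N$
\[
q_n^{-1/5}-q_{n+1}^{-1/5}\ge q_n^{-1/5}\Bigl(1-\bigl(1+c\,q_n^{1/5}\bigr)^{-1/5}\Bigr)\ge c',
\]
with $c'>0$ depending only on $u$. Summing, we get $q_1\le(c'(N-1))^{-5}$.

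Suppose that $q_0<0$. Then $\tilde q_n:=-q_{-n}$ is positive and increasing for $0\le n\le N$, and \eqref{eq:blowup} gives $\tilde q_{n+1}-\tilde q_n\ge c\,\tilde q_{n+1}^{\,6/5}\ge c\,\tilde q_n^{\,6/5}$. The same argument yields $-q_0\le(c'N)^{-5}$.

In every case, therefore, $q_1-q_0\le CN^{-5}$. The first inequality in \eqref{eq:blowup} now gives $\eta_0^3\le CN^{-5}$, and $\beta_0-\alpha_0=2\eta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigidity}]
By Remark~\ref{rem:dictionary}~(iii) we may assume that $J<0$. Suppose that $u$ is an invariant graph of height greater than $\rho_*$, and let $\delta,C$ be given by Proposition~\ref{prop:return}. Enlarge $\Sigma$ to a $\tau$-periodic set $\Sigma'$ with finitely many points per period, say $m$, and with gaps of length at most $\delta$.

Each map $t_0\mapsto t_j$ is an increasing homeomorphism commuting with translation by $\tau$. So at most $m(2NM+1)$ values of $t_0$ per period have $t_j\in\Sigma'$ for some $|j|\le NM$. There is thus a closed interval of length $\tau/(2m(2NM+1))$ containing none of them. Its iterates with $|j|\le NM$ lie in gaps of $\Sigma'$, so Proposition~\ref{prop:return} gives
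\[
\frac{\tau}{2m(2NM+1)}\le C\,N^{-5/3}\qquad\text{for all }N\ge2 .
\]
Since $m$, $M$ and $C$ do not depend on $N$, this is false for large $N$.
\end{proof}

\section{From rigidity to escaping orbits: proof of the Main Theorem}\label{sec:escape}

In this section we prove the following alternative, which involves no assumption on $J$.

\begin{theorem}\label{thm:alternative}
There is $\Lambda>0$ such that, for every sufficiently large $\rho$, at least one of the following holds:
\begin{enumerate}[label=\textup{(\alph*)}]
\item there is an invariant graph of height at least $\rho/\Lambda$;
\item there is an orbit $(t_j,s_j)_{j\ge0}$ with $s_0=\rho$, $s_j\ge s_*$ for all $j$, and $s_j\to\infty$.
\end{enumerate}
\end{theorem}

We iterate a horizontal line, keeping at each step only the upper envelope of the image. This is a variant of Birkhoff's construction \cite{Bir32} and of the trimming of curves by Katznelson and Ornstein \cite{KO97}.

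\subsection{Upper envelopes}

Call $v:\R\to[s_*,\infty)$ \emph{admissible} if it is $\tau$-periodic, bounded and right-continuous, and has left limits satisfying $v(t-)\le v(t)$. For a bounded measurable periodic function $v$, set
\[
\cF_j(v):=\frac12\int_0^\tau v^2\dd t-\gamma_j .
\]

We need a formula for differences of these quantities. Fix $d_1\in(d_*/2,d_*)$. Let $a,b$ be measurable maps commuting with translation by $\tau$, such that $a(t)-t$ and $t'-b(t')$ take values in a compact subset of $(0,d_*/2]$. Consider the sets
\[
X_a:=\{(t,t'):a(t)\le t'<t+d_1\},\qquad X^b:=\{(t,t'):t'-d_1<t\le b(t')\},
\]
modulo translation by $(\tau,\tau)$, and the measure $\mathfrak m_j:=(S_j^+S_j^-/\sn d)\dd t\dd t'$. By \eqref{eq:twist}, its density equals both $-\partial_{t'}\frac12(S_j^+)^2$ and $\partial_t\frac12(S_j^-)^2$. Integrate first in $t'$ over $X_a$, and first in $t$ over $X^b$. Together with Lemma~\ref{lem:basic}~(c), this gives
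\begin{equation}\label{eq:flux}
\cF_{j+1}\bigl(S_j^-(b(\cdot),\cdot)\bigr)-\cF_j\bigl(S_j^+(\cdot,a(\cdot))\bigr)=\mathfrak m_j(X^b)-\mathfrak m_j(X_a).
\end{equation}

\begin{lemma}\label{lem:envelope}
Let $v$ be admissible and let $a(t)$ be the first component of $f_j(t,v(t))$. Define
\[
b(t'):=\max\{t:a(t)\le t'\},\qquad v^+(t'):=S_j^-(b(t'),t').
\]
Then:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $b$ is non-decreasing, commutes with translation by $\tau$, and $f_j\bigl(b(t'),v(b(t'))\bigr)=(t',v^+(t'))$;
\item $v^+$ is admissible, provided that $\inf v^+\ge s_*$;
\item $\cF_{j+1}(v^+)\ge\cF_j(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:twist}, the first component of $f_j(t,s)$ decreases with $s$. So $a$ is right-continuous with $a(t-)\ge a(t)$, hence lower semicontinuous, and the maximum defining $b$ exists. For $t>b(t')$ we have $a(t)>t'$. Right-continuity then forces $a(b(t'))=t'$, and (a) follows.

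If $t_n'\downarrow t'$, then $b(t_n')$ decreases to some $t\ge b(t')$. We have $a(t)=\lim t'_n=t'$, so $t=b(t')$. Thus $b$ is right-continuous. Since $b$ is non-decreasing and $S_j^-$ is continuous and increasing in its first variable, $v^+$ is right-continuous with $v^+(t'-)\le v^+(t')$. It is bounded by \eqref{eq:step}. This proves (b).

Finally, $X_a\subset X^b$ by the definition of $b$, so (c) follows from \eqref{eq:flux}.
\end{proof}

Start from $v_0\equiv\rho$. As long as $v_n$ is admissible, apply Lemma~\ref{lem:envelope} with $j=n$, and call the resulting functions $a_n$, $b_{n+1}$ and $v_{n+1}$. By part (a), every point of the graph of $v_n$ is the end of an orbit segment $(t_j,s_j)_{0\le j\le n}$ with $s_j=v_j(t_j)$ and $t_{j-1}=b_j(t_j)$.

\begin{lemma}\label{lem:harnack}
There is $\Lambda_0$ such that, for all large $\rho$, every $v_n$ is defined and admissible, and
\[
\rho/2\le\sup v_n\le\Lambda_0\inf v_n .
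\]
\end{lemma}

\begin{proof}
Suppose that $v_0,\dots,v_{n-1}$ are admissible. Then $v_n$ is defined and $v_n\ge s_*-B\ge4B$. Take two points of its graph and the orbit segments $(t_j,s_j)$ and $(\tilde t_j,\tilde s_j)$ ending at them. After a translation, $\tilde t_n\le t_n\le\tilde t_n+\tau$. The maps $b_j$ are monotone, so $\tilde t_j\le t_j\le\tilde t_j+\tau$ for all $j$.

If $n\le\tilde s_n/(4B)$, then $s_0=\tilde s_0$ gives $\tilde s_n-s_n\le2Bn\le\tilde s_n/2$, so $\tilde s_n\le2s_n$.

Otherwise let $m:=\lceil\tilde s_n/(4B)\rceil$. Then $m\le n$ and $m\le\tilde s_n/(2B)$. Hence $\tilde s_j\ge\tilde s_n/2$ for $n-m\le j\le n$, and \eqref{eq:step} gives $\tilde t_n-\tilde t_{n-m}\le c_2/B$. Therefore
\[
\tau+\frac{c_2}B\ge t_n-t_{n-m}\ge\sum_{i=1}^m\frac{c_1}{s_n+Bi}\ge\frac{c_1}B\log\frac{s_n+B(m+1)}{s_n+B}\ge\frac{c_1}B\log\frac{\tilde s_n}{8s_n}.
\]
In both cases $\tilde s_n\le\Lambda_0s_n$, where $\Lambda_0:=8\exp((B\tau+c_2)/c_1)$.

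By Lemma~\ref{lem:envelope}~(c), $\cF_n(v_n)\ge\cF_0(v_0)$. If $\rho$ is large, independently of $n$, this implies $\sup v_n\ge\rho/2$ and then $\inf v_n\ge\rho/(2\Lambda_0)\ge s_*$. So $v_n$ is admissible, and the induction continues.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alternative}]
Put $\Lambda:=2\Lambda_0$. The sequence $\cF_n(v_n)$ is non-decreasing.

\smallskip
\noindent{\bf Case 1: $\cF_n(v_n)\to\infty$.} By Lemma~\ref{lem:harnack}, $\inf v_n\to\infty$. For each $n$ choose an orbit segment of length $n$ on the graphs of $v_0,\dots,v_n$, starting at a time in $[0,\tau]$. Let $t_0$ be a limit point of the starting times. By continuity of the maps $f_j$, the orbit of $(t_0,\rho)$ is defined for all $j\ge0$ and satisfies $s_j\ge\inf v_j$. This is (b).

\smallskip
\noindent{\bf Case 2: $\cF_n(v_n)$ is bounded.} By Lemma~\ref{lem:harnack}, the $v_n$ are uniformly bounded. For $i\in\Z/2\Z$ define
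\[
u_i:=\sup v_n,\qquad\bar a_i:=\inf a_n,\qquad\bar b_i:=\sup b_n,
\]
where $n\ge1$ runs over the integers of parity $i$. Then $u_i\ge\rho/\Lambda$, the map $\bar b_i$ is non-decreasing, and by \eqref{eq:twist}
\begin{equation}\label{eq:limit}
u_i(t)=S_i^+(t,\bar a_i(t))=S_{i-1}^-(\bar b_i(t),t).
\end{equation}
If $t'>\bar a_i(t)$, then $t'\ge a_n(t)$ for some $n$ of parity $i$, so $t\le b_{n+1}(t')\le\bar b_{i+1}(t')$. Thus $X_{\bar a_i}\subset X^{\bar b_{i+1}}$ up to a null set, and \eqref{eq:flux} gives $\cF_{i+1}(u_{i+1})\ge\cF_i(u_i)$ for both values of $i$. Both inequalities must then be equalities, so the two sets differ by a null set. By Fubini's theorem, $\bar a_i$ agrees almost everywhere with the non-decreasing function
\[
g_i(t):=\inf\{t':\bar b_{i+1}(t')\ge t\}.
\]

Taking one-sided limits in \eqref{eq:limit} along this set of full measure, we find
\[
S_i^+\bigl(t,g_i(t\pm)\bigr)=S_{i-1}^-\bigl(\bar b_i(t\pm),t\bigr)\qquad\text{for every }t .
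\]
By \eqref{eq:twist}, a jump of $g_i$ would make the left side jump down, while a jump of $\bar b_i$ would make the right side jump up. So $g_i$ and $\bar b_i$ are continuous. It follows that $u_i$ is continuous and equals $S_i^+(t,g_i(t))$ everywhere.

The map $\bar b_{i+1}$ is continuous and non-decreasing, and its generalized inverse $g_i$ is continuous. Hence it is a homeomorphism with inverse $g_i$. Therefore
\[
f_i(t,u_i(t))=\bigl(g_i(t),S_i^-(t,g_i(t))\bigr)=\bigl(g_i(t),u_{i+1}(g_i(t))\bigr),
\]
and $(u_0,u_1)$ is an invariant graph. This is (a).
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proof}[Proof of \textup{(i)} and \textup{(ii)}]
In both cases the two-wall system of Remark~\ref{rem:dictionary} has $J\ne0$. For large $\rho$, Theorem~\ref{thm:rigidity} excludes alternative (a) of Theorem~\ref{thm:alternative}. So there is an orbit with $s_0=\rho$ and $s_j\to\infty$.

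For a table, it gives a point $x_0$ of tangent length $\rho$ with $|T^jx_0|=s_j+O(1)\to\infty$. For a wall, the particle leaves the fixed wall with speed $\rho$ and has speed $s_j+O(1)$ after the $j$-th impact. Moreover, $t_{j+1}-t_j\ge c_1/(\rho+Bj)$ by \eqref{eq:step}, so $t_j\to\infty$ and the motion is defined for all later times.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
On each type $J$ is continuous, which gives openness. For density, take a table, and let $\theta_*\in\Sigma$ be the initial point of an arc on which $r>0$. Let $\psi$ be a periodic function supported in a short interval $[\theta_*,\theta_*+\varepsilon_0]$, smooth away from $\theta_*$, and equal to $(\theta-\theta_*)^2$ just to the right of $\theta_*$. If $\varepsilon_0$ is small, $\psi$ vanishes on $\Sigma\cup(\Sigma+\pi)$.

For small $\varepsilon$, the function $h+\varepsilon\psi$ is the support function of a table of the same type. Its width is unchanged at the points of $\Sigma$, and its jump invariant is $J(K)+2\varepsilon\,w(\theta_*)^3$. This vanishes for at most one $\varepsilon$. The same perturbation works for walls.
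\end{proof}

\appendix

\section{Properties of the impact maps}\label{app:proofs}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
Write $a:=h_j(t)$, $b:=h_{j+1}(t')$, and let $a',b'$ be the corresponding derivatives. Recall that $\cs'=-k\sn$ and $\cs^2+k\sn^2=1$.

(a) The functions $h_j$ and $h_j'$ are Lipschitz. So $S_j^\pm$ are locally Lipschitz and
\begin{equation}\label{eq:Sasymp}
S_j^\pm(t,t')=w(t)/d+O(1).
\end{equation}
In particular they are positive if $d_*$ is small. Direct differentiation gives
\[
\partial_{t'}S_j^+=\frac{b'\sn d-a-b\cs d}{\sn^2d},\qquad\partial_tS_j^-=\frac{a'\sn d+b+a\cs d}{\sn^2d},
\]
which is \eqref{eq:twist}.

(b) As $t'$ goes from $t$ to $t+d_*$, the function $S_j^+(t,t')$ decreases from $+\infty$ to a value bounded uniformly in $t$. For large $s$ this gives the existence, uniqueness and continuity of $t'$. The estimates \eqref{eq:step} follow from \eqref{eq:Sasymp}, after increasing $s_*$ if necessary. The map $f_j$ is injective because $S_j^-$ is strictly increasing in $t$.

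By \eqref{eq:reflection}, the motion after the impact is
\[
y(x)=-a\cs(x-t)+(s-a')\sn(x-t).
\]
The equation $y(t')=b$ is equivalent to $s=S_j^+(t,t')$, and then $\dot y(t')-b'=S_j^-(t,t')$. On $[t,t']$ we have $\dot y\ge s/2-O(1)$, which exceeds the speeds of both walls if $s_*$ is large. So there is no impact between $t$ and $t'$.

(c) Consider the classical generating function
\[
L(t,t'):=\frac{2ab+(a^2+b^2)\cs d}{2\sn d}.
\]
Regarded as a function of $a,b,d$, it satisfies
\[
\partial_aL=\frac{b+a\cs d}{\sn d},\qquad\partial_bL=\frac{a+b\cs d}{\sn d},\qquad -2\partial_dL=(\partial_aL)^2+ka^2=(\partial_bL)^2+kb^2 .
\]
Since $S_j^+=\partial_aL+a'$ and $S_j^-=\partial_bL-b'$, it follows that
\[
\partial_tL=\tfrac12(S_j^+)^2-\tfrac12(a'^2-ka^2),\qquad\partial_{t'}L=-\tfrac12(S_j^-)^2+\tfrac12(b'^2-kb^2).
\]
The function $t\mapsto L(t,t+d)$ is periodic. Integrating its derivative over a period proves (c).
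\end{proof}

\section{Piecewise circular tables with escaping orbits}\label{app:examples}

Let $V_1,V_2,V_3$ be the vertices of a triangle in counterclockwise order. Let $a,b,c$ be the lengths of the opposite sides and $\Delta$ the area. For large $\varrho$, replace each side by the outward minor arc of radius $\varrho$ with the same endpoints. The result is a piecewise smooth table $K_\varrho$ with three corners.

\begin{proposition}
We have
\[
\lim_{\varrho\to\infty}J(K_\varrho)=6\Delta^2\,\frac{(a^2-b^2)(b^2-c^2)(c^2-a^2)}{a^2b^2c^2}.
\]
Consequently, if the triangle is scalene and $\varrho$ is large, the outer billiard about $K_\varrho$ has orbits escaping to infinity.
\end{proposition}

\begin{proof}
Let $\theta$ be the normal angle of the side $V_2V_3$, so that $\bt(\theta)=(V_3-V_2)/a$, and let $H:=2\Delta/a$ be the corresponding altitude. The arc over this side has normal angles in $[\theta-\varepsilon,\theta+\varepsilon]$, where $\sin\varepsilon=a/(2\varrho)$. The radius of curvature jumps by $\varrho$ at $\theta-\varepsilon$ and by $-\varrho$ at $\theta+\varepsilon$. For large $\varrho$, the supporting lines with the opposite normals pass through $V_1$. Hence
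\begin{align*}
w(\theta-\varepsilon)&=H\cos\varepsilon-(V_2-V_1)\cdot\bt(\theta)\sin\varepsilon,\\
w(\theta+\varepsilon)&=H\cos\varepsilon+(V_3-V_1)\cdot\bt(\theta)\sin\varepsilon .
\end{align*}
Since $(V_2+V_3-2V_1)\cdot\bt(\theta)=(b^2-c^2)/a$, the contribution of this arc to $J(K_\varrho)$ is
\[
\varrho\bigl(w(\theta-\varepsilon)^3-w(\theta+\varepsilon)^3\bigr)\longrightarrow-\tfrac32H^2(b^2-c^2)=-6\Delta^2\,\frac{b^2-c^2}{a^2}.
\]
Add the three contributions and use the identity
\[
\frac{y-z}x+\frac{z-x}y+\frac{x-y}z=-\frac{(x-y)(y-z)(z-x)}{xyz}.
\]
The last assertion follows from the Main Theorem.
\end{proof}

\begin{remark}
The closed $\delta$-neighbourhood of $K_\varrho$ has a $C^1$ boundary made of six circular arcs. Its jump invariant is $\sum(w+2\delta)^3[r]$, which is non-zero for small $\delta$ whenever $J(K_\varrho)\ne0$. So it also has escaping orbits. For the triangle itself, by contrast, all orbits are bounded \cite{GS92}.
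\end{remark}

\end{document}
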